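\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\NN}{\mathcal{N}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\mm}{\mathbf{m}}

\title[Hypercubic sorting and selection networks]
{The optimal depth of hypercubic sorting and selection networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{68P10 (Primary), 68Q17, 68W10 (Secondary)}

\begin{document}

\begin{abstract}
  A comparator network is hypercubic if its layers are joined by perfect
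  shuffles and their inverses. We prove that the least depth of a
  hypercubic sorting network on $n$ inputs is $\Theta(\log n\log\log n)$.
  This closes the gap between Plaxton's upper bound
  $2^{O(\sqrt{\log\log n})}\log n$ and the lower bound
  $\Omega(\log n\log\log n/\log\log\log n)$ of Plaxton and Suel. The
  construction rests on a R\'enyi-type measure of the failure to sort,
  whose exponents multiply when two networks are joined by a random
  permutation. We also determine the optimal depth for selecting an item
  of any given rank, and for sorting with a given failure probability. In
  particular, finding the median is as hard as sorting.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In parallel sorting, it is common to place $n=2^d$ items on the vertices
of a $d$-dimensional cube and to compare them along one direction at a
time. The basic fact is due to Batcher~\cite{Batcher}:

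\smallskip

{\em Two sorted lists can be merged in one sweep through the $d$
directions.}

\smallskip

\noindent
Repeated merging sorts in depth $O(\log^2 n)$. Since a sweep only ever
moves on to a neighbouring direction, it can be carried out by perfect
shuffles~\cite{Stone}. Networks that step back and forth through the
directions in this way are called {\em hypercubic}, or {\em
shuffle-unshuffle}, networks. They run with constant slowdown on the
hypercube and on its bounded-degree relatives, such as the butterfly, the
cube-connected cycles and the shuffle-exchange graph.

With unrestricted wiring, depth $O(\log n)$ is enough to sort, by the
theorem of Ajtai, Koml\'os and Szemer\'edi~\cite{AKS}. For hypercubic
networks, Leighton and Plaxton~\cite{LP} showed that depth $O(\log n)$ is
enough to sort almost all inputs, and Plaxton~\cite{Plaxton} (see also
\cite{LP}) sorted all inputs in depth
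\[
  2^{O(\sqrt{\log\log n})}\,\log n .
\]
Plaxton and Suel~\cite{PS2} then proved that sorting all inputs requires
depth
\[
  \Omega\Bigl(\frac{\log n\,\log\log n}{\log\log\log n}\Bigr).
\]
To our knowledge these are still the best published bounds. We improve
both of them until they meet.

\smallskip

\noindent {\bf Theorem A.} (Theorem~\ref{thm:sort}.) {\em The least depth
of a hypercubic sorting network on $n$ inputs is
$\Theta(\log n\,\log\log n)$.}

\smallskip

The upper bound comes from a recursion $T(2d)\le 2T(d)+O(d)$. The Sharesort
algorithm of Cypher and Plaxton~\cite{CP} follows a recursion of the same
shape, but it routes items according to computed ranks, which a network
cannot do. The difficulty for networks is to keep the coefficient $2$,
since any larger constant costs a power of $d$. We therefore run the
recursion on networks that need not sort at all. Their quality is measured
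by the sum of the $\alpha$-th powers of the probabilities of the wrong
outputs, which we call the {\em $\alpha$-defect}. For $\alpha=1$ this bounds
a failure probability, while for $\alpha\le 1/n$ it essentially counts the
wrong outputs. Two copies of a network, joined by a suitable permutation,
turn $\alpha$ into $\alpha^2$. A single copy, run on all blocks of a larger
cube, is enough to keep $\alpha$ while increasing the dimension.

The lower bound holds for any order of the directions. Its proof can be
aimed at a prescribed rank, and so it also applies to selection networks,
a question that goes back to Plaxton and Suel. We know of no earlier
superlogarithmic bound for this problem.

\smallskip

\noindent {\bf Theorem B.} (Theorem~\ref{thm:select}.) {\em For
$4\le k\le n/2$, the least depth of a hypercubic network that selects the
$k$-th largest of $n$ inputs is $\Theta(\log n+\log k\,\log\log k)$.}

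\smallskip

By contrast, algorithms that route adaptively can select in time
$O(\log n\log^* n)$ on the same machines~\cite{BFMPP}. Our last result
interpolates between Theorem~A and the probabilistic networks of
\cite{LP}.

\smallskip

\noindent {\bf Theorem C.} (Theorem~\ref{thm:prob}.) {\em For
$1\le s\le\log n$, the least depth of a hypercubic network that sorts all
but a fraction $2^{-2^s}$ of the input permutations is
$\Theta(\log n+s\log s)$.}

\smallskip

Several ingredients are borrowed, and we point them out here.

(1) {\em Tournaments.} The plan of playing a butterfly tournament, sorting
blocks and then merging, with the unreliable wires treated separately, is
that of Leighton and Plaxton~\cite{LP}. Our estimate for the tournament is
the usual one from the theory of polar codes \cite{Arikan,AT,GX}.

(2) {\em Random permutations.} Plaxton's construction~\cite{Plaxton}
already exploits that a small family of zero-one inputs behaves like
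random inputs after a random permutation. The inequalities we use for
fractional powers are familiar from Gallager's random coding
bound~\cite{Gallager}.

(3) {\em The adversary.} Following a set of uncompared items of
consecutive ranks, and protecting it by offsets, is the method of Plaxton
and Suel~\cite{PS1,PS2}. We choose the offsets through one random linear
function, count reuses of directions at all scales together, and keep the
set centred at a fixed rank.

\smallskip

Our networks are obtained by averaging. We do not give an efficient
deterministic construction, and the constants are large. The upper bound
in Theorem~A also bounds the sorting number of the hypercube graph in the
sense of \cite{BRS}. The lower bound does not extend to that model, in
which one layer may use several directions.

\section{Networks on the cube}

Throughout, $n=2^d$ and logarithms are binary. Implied constants are
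absolute, and `large' means larger than an absolute constant. The {\em
wires} are the points $x\in\{0,1\}^d$, ordered by the value of
$\sum_i x_i2^{i-1}$. A {\em block} of size $2^b$ is a subcube spanned by
the directions $1,\dots,b$; it consists of consecutive wires. A network
{\em sorts} an input if the output is nondecreasing.

\begin{definition}
  A {\em layer in direction $i$} applies one gate to each pair of wires
  that differ only in coordinate $i$. Each gate is the identity, the
  exchange, or a comparator of either orientation. A {\em cube network} is
  a sequence of layers. Its {\em word} is the sequence of their directions,
  and its {\em depth} is their number.

  A cube network is {\em hypercubic} if consecutive letters of its word
  differ by at most one modulo $d$. It is {\em closed} if the word begins
  and ends with $1$, and consecutive letters differ by at most one as
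  integers.
\end{definition}

Closed networks are hypercubic, and can be composed. A closed network on
$2^b$ wires can be run on all blocks of size $2^b$ at once, and the result
is again closed. All our constructions are closed, and all our lower
bounds hold for arbitrary cube networks, with the outputs read in any
fixed order.

\begin{remark}
  The perfect shuffle rotates the coordinates. A network built from
  shuffles and unshuffles is therefore a hypercubic network in rotating
  coordinates. Conversely, inserting identity layers between equal letters
  turns a closed network into a shuffle-unshuffle network. Up to a factor
  two and an additive $O(d)$ for permutations at the ends, our definition
  agrees with those of \cite{LP,PS2}.
\end{remark}

We need the zero-one principle \cite[\S5.3.4]{Knuth}, and the following
classical constructions.

\begin{lemma}[Bene\v s \cite{Benes}, Batcher \cite{Batcher}]\label{lem:tools}
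  There are closed networks for the following tasks.
  \begin{enumerate}
    \item Applying any fixed permutation of the wires, in depth $2d-1$.
    \item Merging the sorted contents of two fixed disjoint lists of
    wires, without disturbing the other items, in depth $O(d)$.
    \item Sorting, in depth $O(d^2)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Item (1) is the Bene\v s network, with word $1,\dots,d,\dots,1$. Batcher's
  merger, with word $d,\dots,1$, sorts every sequence that first increases
  and then decreases. For (2), use (1) to line up the first list, then the
  other items, then the reversed second list. Run the merger as if the
  other items were $+\infty$. Their paths do not depend on the input, so
  the gates they meet can be replaced by identities and exchanges. Finish
  with (1). Item (3) follows by repeated merging.
\end{proof}

\section{The defect of a network}

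For $y\in\{0,1\}^n$, let $|y|$ be its {\em weight}, the number of ones.
Networks preserve weight.

\begin{definition}
  Let $P_\NN(y)$ be the probability that the network $\NN$ outputs $y$,
  when the input is uniformly distributed among the zero-one vectors of
  weight $|y|$. For $0<\alpha\le1$, the {\em $\alpha$-defect} of $\NN$ is
  \[
    \Phi_\alpha(\NN)=\sum_{y\text{ unsorted}}P_\NN(y)^\alpha .
  \]
\end{definition}

\begin{lemma}\label{lem:defect}
  The defect has the following properties.
  \begin{enumerate}
    \item $\Phi_{q\alpha}(\NN)\le\Phi_\alpha(\NN)^q$ for $1\le q\le1/\alpha$.
    \item $\sum_{|y|=m}P_\NN(y)^\alpha\le1+\Phi_\alpha(\NN)$ for every $m$.
    \item A uniformly random permutation is left unsorted with probability
    at most $\Phi_1(\NN)$.
    \item If $\alpha\le1/n$ and $\Phi_\alpha(\NN)<1/2$, then $\NN$ sorts
    all inputs.
  \end{enumerate}
\end{lemma}

\begin{proof}
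  Item (1) is the inequality $\sum a_i^q\le(\sum a_i)^q$, and (2) holds
  because only one vector of each weight is sorted. If a permutation is
  left unsorted, then so is, for some $m$, the vector that marks its $m$
  largest entries. This vector is uniform of weight $m$, so a union bound
  gives (3). For (4), a vector $y$ that occurs as an output has
  $P_\NN(y)\ge2^{-n}$, and hence $P_\NN(y)^\alpha\ge1/2$. So no unsorted
  vector occurs, and the zero-one principle applies.
\end{proof}

The reason for considering all exponents together is that they multiply.

\begin{proposition}\label{prop:compose}
  Let $\NN$ and $\NN'$ be networks on $n$ wires, and let
  $0<\alpha,\beta\le1$. There is a permutation $\sigma$ of the wires such
  that
  \[
    \Phi_{\alpha\beta}(\NN'\circ\sigma\circ\NN)
    \le\bigl(1+\Phi_\alpha(\NN)\bigr)^\beta\,\Phi_\beta(\NN').
  \]
\end{proposition}

\begin{proof}
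  Choose $\sigma$ uniformly at random, and write
  $P_\sigma=P_{\NN'\circ\sigma\circ\NN}$. Since $t\mapsto t^\alpha$ is
  subadditive, we have for every $z$
  \[
    P_\sigma(z)^\alpha\le
    \sum_{|y|=|z|}P_\NN(y)^\alpha\,\mathbf 1\bigl[\NN'(\sigma y)=z\bigr].
  \]
  For fixed $y$, the vector $\sigma y$ is uniform of weight $|y|$, so the
  indicator has expectation $P_{\NN'}(z)$. Lemma~\ref{lem:defect}~(2)
  gives $\EE\,P_\sigma(z)^\alpha\le(1+\Phi_\alpha(\NN))P_{\NN'}(z)$. By
  concavity of $t\mapsto t^\beta$,
  \[
    \EE\,P_\sigma(z)^{\alpha\beta}
    \le\bigl(1+\Phi_\alpha(\NN)\bigr)^\beta P_{\NN'}(z)^\beta .
  \]
  Sum over the unsorted $z$, and take $\sigma$ no worse than average.
\end{proof}

\begin{remark}
  A network with $\Phi_\alpha\le1$ has at most $2^{\alpha n}$ unsorted
  outputs, but such a count would be too weak as an induction hypothesis.
  After permuting, the second network sees about $2^{\alpha n}$ random
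  inputs. We need it to have only about $2^{\alpha\beta n}$ outputs on
  these, and the defect controls this for all $\alpha$ at once.
\end{remark}

\section{The butterfly tournament}

In this section we show that $O(d)$ layers bring a random input close to
sorted order, with a very small failure probability. We put
\[
  \delta=2^{-n^{1/60}} .
\]

The {\em tournament} has word $1,\dots,d$. All its gates are comparators,
and layer $i$ sends the larger item to the wire with $x_i=1$. We close it
up with identity layers. Suppose that the input bits are independent, each
equal to $1$ with probability $p$, and let $f_x(p)$ be the probability that
output $x$ is $1$. The two bits entering a comparator are independent and
have the same law. Hence $f_x(p)=Z_d$, where $Z_0=p$ and
\begin{equation}\label{eq:polar}
  Z_i=Z_{i-1}^2\ \text{ if }x_i=0,\qquad
  Z_i=2Z_{i-1}-Z_{i-1}^2\ \text{ if }x_i=1 .
\end{equation}
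Each $f_x$ increases from $0$ to $1$, and $\sum_xf_x(p)=np$.

\begin{lemma}\label{lem:polar}
  For large $d$ and every $p$, at most $n^{59/60}$ wires $x$ satisfy
  $\delta<f_x(p)<1-\delta$.
\end{lemma}

\begin{proof}
  Choose $x$ uniformly at random, and put $V_i=\sqrt{Z_i(1-Z_i)}$. Given
  $Z_i=z$, the Cauchy--Schwarz inequality shows that the expectation of
  $V_{i+1}$ is
  \[
    \tfrac12V_i\bigl(\sqrt{z(1+z)}+\sqrt{(1-z)(2-z)}\bigr)
    \le\tfrac{\sqrt3}{2}V_i\le2^{-1/5}V_i .
  \]
  Put $u=\lfloor d/10\rfloor$ and $t=d-u$, and let $Y=\min(Z_t,1-Z_t)$.
  Since $Y\le2V_t^2$ and $V_0\le1/2$, we have $\EE\sqrt Y\le2^{-t/5}$. By
  Markov's inequality, except with probability $2^{-t/10}$,
  \[
    Y\le2^{-t/5}\le2^{-u-1}.
  \]

  Replacing $Z_i$ by $1-Z_i$ interchanges the two maps in
  \eqref{eq:polar}, so it is enough to treat the case $Z_t\le2^{-u-1}$.
  Put $W_i=2^{u-i}Z_{t+i}$, so that $W_0\le1/2$. If $x_{t+i+1}=1$ then
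  $W_{i+1}\le W_i$, and otherwise $W_{i+1}\le W_i^2$. By Hoeffding's
  inequality, at least $u/4$ of the last $u$ coordinates are zero, except
  with probability $e^{-u/8}$. In that case
  \[
    Z_d=W_u\le2^{-2^{u/4}}\le\delta .
  \]
  The total exceptional probability is
  $2^{-t/10}+e^{-u/8}=O(n^{-0.018})$, which is less than $n^{-1/60}$ for
  large $d$.
\end{proof}

\begin{definition}
  Divide the wires into $r\ge2$ blocks of size $B=n/r$. The {\em profile}
  of a zero-one vector is the list $\mm=(m_1,\dots,m_r)$ of the weights of
  its blocks. A profile is {\em tidy} if there is an $i$ with $1\le i<r$
  such that $m_j=0$ for $j<i$, and $m_j=B$ for $i+1<j<r$.
\end{definition}

Thus a tidy profile is unrestricted on two adjacent blocks and on the last
block. There are at most $r(B+1)^3$ tidy profiles.

\begin{proposition}\label{prop:tidy}
  Let $d$ be large, and let $r$ be a power of two with
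  $2\le r\le n^{1/200}$. There is a closed network $\TT$ of depth $O(d)$
  such that, for every $m$, a uniform input of weight $m$ gives an output
  with tidy profile, except with probability at most $n(n+1)\delta$.
\end{proposition}

\begin{proof}
  Put $p_j=j/2r$ for $0\le j\le2r$. Call a wire $x$ {\em good} if none of
  the numbers $f_x(p_j)$ lies strictly between $\delta$ and $1-\delta$. By
  Lemma~\ref{lem:polar}, at most $(2r+1)n^{59/60}\le B$ wires are not
  good. The {\em index} of a good wire is the least $j$ with
  $f_x(p_j)\ge1-\delta$; it lies between $1$ and $2r$. A wire of index $j$
  contributes at least $1-2\delta\ge1/2$ to the sum of nonnegative terms
  \[
    \sum_x\bigl(f_x(p_j)-f_x(p_{j-1})\bigr)=\frac n{2r},
  \]
  so at most $B$ wires have any given index.

  Let $\TT$ be the tournament followed by a fixed permutation. This
  permutation puts the wires that are not good in the last block, and
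  fills up that block arbitrarily. It lists the remaining wires by
  decreasing index.

  Given $m$, put $p=m/n$ and choose $j$ with $p_{j-1}\le p\le p_j$. For
  independent input bits of mean $p$, except with probability $n\delta$,
  all good wires of index greater than $j$ carry $0$, and all those of
  index less than $j$ carry $1$. The first $r-1$ blocks then consist of
  zeros, a run of at most $B$ arbitrary bits, and ones. So the profile is
  tidy. Finally, $m$ is the most likely weight of the input, and has
  probability at least $1/(n+1)$. Conditioning on it gives the assertion.
\end{proof}

\section{Sorting by repeated squaring}

Proposition~\ref{prop:compose} improves the exponent on a fixed cube. We
now show how to enlarge the cube with a fixed exponent. It is essential
that the given network is run only once.

\begin{proposition}\label{prop:extend}
  Let $d$ be large, let $1\le d-b\le d/200$, and let
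  $n^{-1/200}\le\alpha\le1$. Let $\NN$ be a closed network of depth $T$ on
  $2^b$ wires, with $\Phi_\alpha(\NN)\le1$. Then there is a closed network
  $\NN^+$ of depth $T+O(d)$ on $n=2^d$ wires, with
  \[
    \Phi_\alpha(\NN^+)\le n^4\,\Phi_\alpha(\NN)+2^{-n^{1/100}} .
  \]
\end{proposition}

\begin{proof}
  Put $B=2^b$, $r=n/B$ and $\Phi=\Phi_\alpha(\NN)$. The network $\NN^+$
  has four stages.
  \begin{enumerate}
    \item Apply the network $\TT$ of Proposition~\ref{prop:tidy}.
    \item Permute each block, by permutations
    $\sigma=(\sigma_1,\dots,\sigma_r)$ to be chosen.
    \item Run $\NN$ on all blocks at once.
    \item Merge three lists: the odd-numbered blocks among the first
    $r-1$, the even-numbered blocks among them, and the last block.
  \end{enumerate}
  The depth is $T+O(d)$ by Lemma~\ref{lem:tools}.

  Let $y=(y_1,\dots,y_r)$ be the vector after stage (3), written in
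  blocks. If its profile is tidy and every $y_i$ is sorted, then the three
  lists are sorted, and so is the output. Call all other vectors $y$ {\em
  faulty}. Let $R_\sigma(y)$ be the probability of reaching $y$ from a
  uniform input of weight $|y|$. By subadditivity,
  \begin{equation}\label{eq:faulty}
    \Phi_\alpha(\NN^+)\le\sum_{y\text{ faulty}}R_\sigma(y)^\alpha .
  \end{equation}

  Choose the $\sigma_i$ independently and uniformly. Let $Q(\mm)$ be the
  probability that $\TT$ produces the profile $\mm$ from a uniform input
  of weight $\sum m_i$. Given the output of $\TT$, the blocks after stage
  (2) are independent, and each is uniform of its weight. So if $y$ has
  profile $\mm$, then $\EE R_\sigma(y)=Q(\mm)\prod_iP_\NN(y_i)$, and by
  concavity
  \[
    \EE\,R_\sigma(y)^\alpha\le Q(\mm)^\alpha\prod_{i=1}^rP_\NN(y_i)^\alpha .
  \]
  We sum this bound over the faulty vectors, one profile at a time, using
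  Lemma~\ref{lem:defect}~(2).

  In a tidy profile, all but at most three blocks are constant, and these
  contribute a factor $1$. One of the remaining blocks must be unsorted,
  so the profile contributes at most $3\Phi(1+\Phi)^2\le12\Phi$.
  Altogether the tidy profiles contribute at most
  $12\,r(B+1)^3\Phi\le n^4\Phi$.

  There are at most $n^r$ other profiles, and each contributes at most
  $(n(n+1)\delta)^\alpha2^r$. Since $r\le n^{3/600}$ and
  $\alpha n^{1/60}\ge n^{7/600}$, their total is at most
  \[
    (2n)^r\,n(n+1)\,2^{-n^{7/600}}\le2^{-n^{1/100}}
  \]
  for large $d$. This bounds the expectation of the right-hand side of
  \eqref{eq:faulty}, and we take $\sigma$ no worse than average.
\end{proof}

Both constructions make the defect somewhat larger. By
Lemma~\ref{lem:defect}~(1), this can be repaired at the price of a constant
factor in the exponent. The following definition keeps the account.

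\begin{definition}
  A closed network $\NN$ on $2^d$ wires {\em has strength $\ell\ge0$} if
  $\Phi_{2^{-\ell}}(\NN)\le2^{-d}$.
\end{definition}

A network of strength $\ell$ also has every smaller strength. For $d\ge2$,
a network of strength $d$ sorts, by Lemma~\ref{lem:defect}~(4).

\begin{lemma}\label{lem:strength}
  Let $b$ be large, and suppose that there is a network of strength
  $\ell\ge1$ and depth $T$ on $2^b$ wires.
  \begin{enumerate}
    \item There is a network of strength $2\ell-1$ and depth at most
    $2T+2b$ on $2^b$ wires.
    \item Suppose that $200$ divides $b$, that $600\le\ell\le b/200$, and
    that $b\le d\le2b$. Then there is a network of strength $\ell-600$ and
    depth $T+O(b)$ on $2^d$ wires.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For (1), put $\alpha=2^{-\ell}$. Proposition~\ref{prop:compose}, applied
  to two copies of the network, gives $\Phi_{\alpha^2}\le2^{1-b}$. Hence
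  $\Phi_{2\alpha^2}\le2^{2-2b}\le2^{-b}$.

  For (2), go from $b$ to $d$ in at most $200$ steps, each increasing the
  dimension by at most $b/200$. Consider a step from $b'$ to $d'$, starting
  with strength $\ell'$, where $3\le\ell'\le b/200$. Put
  $\alpha=2^{3-\ell'}$, so that $2^{-d'/200}\le\alpha\le1$. By
  Lemma~\ref{lem:defect}~(1), the current network has
  $\Phi_\alpha\le2^{-8b'}$. Since $8b'\ge6d'$,
  Proposition~\ref{prop:extend} gives a network with
  \[
    \Phi_\alpha\le2^{4d'-8b'}+2^{-2^{d'/100}}\le2^{-d'} .
  \]
  So each step adds $O(b)$ to the depth and lowers the strength by $3$.
\end{proof}

\begin{proposition}\label{prop:upper}
  For every $d\ge2$ there is a closed sorting network of depth
  $O(d\log d)$ on $2^d$ wires.
\end{proposition}

\begin{proof}
  Fix a large multiple $b_0$ of $200$, with $b_0\ge200\cdot1202$, and put
  \[
    b_j=2^jb_0,\qquad\ell_j=2^j+1201 .
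  \]
  Then $\ell_j\le b_j/200$. We construct networks of strength $\ell_j$ on
  $2^{b_j}$ wires, and call their depths $T_j$. For $j=0$, take Batcher's
  sorting network, whose defect is zero. To pass from $j$ to $j+1$, apply
  Lemma~\ref{lem:strength}~(2) with $d=2b_j$, and then
  Lemma~\ref{lem:strength}~(1). The resulting strength is
  $2(\ell_j-600)-1=\ell_{j+1}$, and
  \[
    T_{j+1}\le2T_j+O(b_j).
  \]
  Hence $T_j=O(b_j\log b_j)$.

  For $d<b_0$ use Batcher's network. Otherwise choose $j$ with
  $b_j\le d<2b_j$. Lemma~\ref{lem:strength}~(2) gives a network of strength
  $2^j+1$ and depth $O(d\log d)$ on $2^d$ wires. Each application of
  Lemma~\ref{lem:strength}~(1) doubles the quantity $\ell-1$. After
  $\lceil\log 2b_0\rceil$ applications the strength exceeds $d$, and so the
  network sorts. As $b_0$ is a constant, the depth is still $O(d\log d)$.
\end{proof}

\section{Words of small width}

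We turn to lower bounds. The adversary of the next section loses little
during a stretch of layers in which few directions are waiting to be used
again. Here we show that a short word can be cut into few such stretches.

\begin{definition}
  A {\em cut} in a word is a gap between two consecutive positions. The
  {\em width} of the word is the largest number of letters that occur on
  both sides of a single cut, or zero if there is no cut. A {\em piece} is
  a consecutive subword, and its width is computed within the piece.
\end{definition}

Passing to a piece does not increase the width, and appending a letter
increases it by at most one.

\begin{lemma}\label{lem:width}
  Let $s$ be large. Every word of length $T\le\frac1{100}s\log s$ can be
  cut into pieces of length at most $s/4$ whose widths $w_1,\dots,w_p$
  satisfy
  \[
    \sum_{i=1}^p\bigl(w_i+4+2\lceil\log s\rceil\bigr)\le s/2 .
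  \]
\end{lemma}

\begin{proof}
  A {\em link} is a pair of successive occurrences of the same letter.
  There are at most $T$ links. The number of letters on both sides of a cut
  is the number of links that straddle it.

  For each power $\lambda$ of $4$, repeatedly remove from the word the
  shortest prefix of width $\lambda$, for as long as there is one. This
  gives $q_\lambda$ disjoint pieces of width $\lambda$, and a remainder of
  smaller width. In each of the $q_\lambda$ pieces choose $\lambda$ links
  that lie inside the piece and straddle a common cut. Call such a set of
  links a {\em $\lambda$-bundle}.

  For $\mu<\lambda$, a $\lambda$-bundle meets at most one $\mu$-bundle.
  Indeed, a shared link straddles the cut of the $\lambda$-bundle, so the
  piece of the $\mu$-bundle contains both positions next to this cut. Only
  one of the pieces for $\mu$ can do so. A $\lambda$-bundle therefore has
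  at least $\lambda-\lambda/4-\lambda/16-\cdots\ge2\lambda/3$ links that
  lie in no smaller bundle. Bundles of equal size are disjoint, and we
  obtain
  \[
    \sum_\lambda\lambda q_\lambda\le\tfrac32T .
  \]

  At least $\frac1{10}\log s$ powers of $4$ lie between $s^{1/4}$ and
  $s^{1/2}$. One of them has $\lambda q_\lambda\le15T/\log s\le0.15s$. Take
  the division of the word for this $\lambda$, and cut also after every
  $\lfloor s/4\rfloor$ letters. There are then at most
  $q_\lambda+1+\log s$ pieces, of width at most $\lambda$. Each term of the
  sum is at most $2\lambda$, so the sum is at most
  $0.3s+2\sqrt s\,(1+\log s)\le s/2$.
\end{proof}

\section{Uncompared intervals}

Fix a cube network and an integer $k$ with $1\le k<n$. We name the items by
the wires on which they start, so that an {\em input} is a linear order on
the items. The largest item has rank $1$. The {\em run} of an input records
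the position of every item after every layer.

\begin{observation}\label{obs:run}
  Suppose that we change an input without changing the relative order of
  any pair compared in the first $t$ layers. By induction on the layers,
  the run is unchanged up to time $t$.
\end{observation}

\begin{definition}
  A set $M$ of items is {\em $t$-free} for an input if it is an interval of
  the order, and no two of its items are compared in the first $t$ layers.
  It is {\em centred} if exactly half of its items are among the $k$
  largest.
\end{definition}

By the observation, the items of a $t$-free set can be reordered among
themselves without affecting the run up to time $t$.

\begin{lemma}\label{lem:piece}
  Let $M$ be a centred $t$-free set of size $2^j$. Suppose that the next
  $L$ layers form a piece of width $w$, where $1\le L\le j-2$, and let
  \[
    1\le j'\le j-w-4-2\lceil\log L\rceil .
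  \]
  Then $M$ can be reordered so that it contains a centred $(t+L)$-free set
  of size $2^{j'}$.
\end{lemma}

\begin{proof}
  We first set aside some items, to be used for centring at the end. Let
  $D$ be the set of directions in the piece. The subcubes spanned by $D$
  have at most $2^L\le|M|/4$ wires each. So there is a union $U$ of such
  subcubes for which the set $A$ of items of $M$ lying in $U$ at time $t$
  satisfies
  \[
    |M|/4\le|A|\le|M|/2 .
  \]
  No item enters or leaves $U$ during the piece. Since $M$ is an interval,
  the run inside $U$ during the piece depends on the order of $M$ only
  through the order of $A$.

  Let $x(a)\in\{0,1\}^d$ be the position of $a\in A$ at time $t$. Put
  $K=2^{w+1}L$, and choose $\theta_i\in\{0,\dots,K-1\}$ independently and
  uniformly for $i\in D$. Order $A$ by the function
  \[
    g(a)=\sum_{i\in D}\theta_i\,x_i(a),
  \]
  breaking ties by a fixed order. Call $a\in A$ {\em spoiled} if during the
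  piece it is compared with some $b\in A$ such that $g(b)=g(a)$. We claim
  that each item is spoiled with probability at most $1/2$.

  For $i\in D$, let $\tau_i$ be the first layer of the piece in direction
  $i$. Let $E_i$ be the set of directions that occur in the piece both
  before and after $\tau_i$, so that $|E_i|\le w$. Call $b\in A$ an {\em
  $i$-rival} of $a$ if, just before layer $\tau_i$, their positions differ
  in coordinate $i$ and agree outside $E_i\cup\{i\}$. An item has at most
  $2^w$ $i$-rivals.

  If $a,b\in A$ are compared during the piece, then they are $i$-rivals for
  some $i$. To see this, note that $x(a)$ and $x(b)$ differ, and only in
  directions from $D$. Among these directions choose $i$ with $\tau_i$
  latest. Just before layer $\tau_i$, the two positions still differ in
  coordinate $i$, and they agree in every other direction not yet used in
  the piece. They cannot be compared before layer $\tau_i$. Hence they also
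  agree in every direction that does not occur in the piece from $\tau_i$
  onwards. The only remaining directions are those of $E_i$.

  Before layer $\tau_i$, two items of $A$ can be compared only if they have
  the same value of $x_i$. Their relative order then does not depend on
  $\theta_i$. So the run inside $U$ before layer $\tau_i$, and with it the
  set of $i$-rivals of $a$, is determined by the other coefficients. Given
  these, an $i$-rival $b$ satisfies $g(b)=g(a)$ for at most one value of
  $\theta_i$, because $x_i(b)\ne x_i(a)$. Thus $a$ is spoiled with
  probability at most $L2^w/K=1/2$, as claimed.

  Fix $\theta$ such that at least half of $A$ is unspoiled. As $g$ takes at
  most $LK$ values, some value is shared by at least
  \[
    \frac{|A|}{2LK}\ge\frac{2^{j-w-4}}{L^2}\ge2^{j'}
  \]
  unspoiled items. Let $M'$ consist of $2^{j'}$ of them. Move $M'$ to the
  top among the items of $A$ with this value of $g$. This reverses no
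  compared pair, so the run inside $U$ is unchanged. Now $M'$ is an
  interval of $A$, and no two of its items are compared up to time $t+L$.

  It remains to place $M\setminus A$. Let $h$ be the number of items of $A$
  above $M'$, so that $h\le|M|/2-|M'|$. The number $(|M|-|M'|)/2-h$ lies
  between $0$ and $|M|/2\le|M\setminus A|$. Put that many items of
  $M\setminus A$ above all of $A$, and the others below all of $A$. The run
  inside $U$ is again unchanged. The set $M'$ is now an interval in the
  exact middle of $M$, and so it is centred.
\end{proof}

\begin{proposition}\label{prop:lower}
  Let $s$ be a large integer with $2^{s-1}\le k\le n-2^{s-1}$, and suppose
  that the network has depth at most $\frac1{100}s\log s$. In any input,
  the $2^s$ items of ranks $k-2^{s-1}+1,\dots,k+2^{s-1}$ can be reordered
  among themselves so that the items of ranks $k$ and $k+1$ are never
  compared.
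\end{proposition}

\begin{proof}
  These items form a centred $0$-free set. Cut the word of the network as
  in Lemma~\ref{lem:width}, and apply Lemma~\ref{lem:piece} to the pieces
  in turn, lowering $j$ by $w_i+4+2\lceil\log s\rceil$ at the $i$-th piece.
  Throughout we have $j\ge s/2$, so the conditions $L\le j-2$ and $j'\ge1$
  hold. At the end we have a nonempty centred interval in which no two
  items are compared. It contains the ranks $k$ and $k+1$.
\end{proof}

\section{Optimal depths}

We can now match the two kinds of bounds. If the items of ranks $k$ and
$k+1$ are never compared on some input, then interchanging their ranks
leaves the run unchanged, by Observation~\ref{obs:run}. The network then
fails to sort at least one of these two inputs. For the same reason it
cannot always deliver the item of rank $k$ on a fixed wire, or the $k$
largest items on a fixed set of $k$ wires.

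\begin{theorem}\label{thm:sort}
  The least depth of a hypercubic sorting network on $2^d$ wires is
  $\Theta(d\log d)$. For large $d$, every cube network that sorts has depth
  greater than $\frac1{100}d\log d$.
\end{theorem}

\begin{proof}
  Combine Proposition~\ref{prop:upper} with Proposition~\ref{prop:lower}
  for $k=n/2$ and $s=d$.
\end{proof}

\begin{theorem}\label{thm:select}
  Let $4\le k\le n/2$. The least depth of a hypercubic network that always
  delivers the $k$-th largest item on a fixed wire is
  $\Theta(d+\log k\,\log\log k)$. The same holds for delivering the $k$
  largest items on a fixed set of $k$ wires, in sorted order or not.
\end{theorem}

\begin{proof}
  Every direction must occur, since otherwise the items of ranks $k$ and
  $k+1$ could start in two halves of the cube that never communicate. So
  the depth is at least $d$. For large $k$, Proposition~\ref{prop:lower}
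  with $s=\lfloor\log k\rfloor+1$ gives the other term of the lower bound.

  For the upper bound we use an observation that goes back to
  Alekseev~\cite{Alekseev}. After a tournament, the item on a wire with $z$
  zero coordinates is less than or equal to at least $2^z$ items. This
  follows by induction on the layers: the larger item at a comparator keeps
  its witnesses, and the smaller one collects two disjoint sets of
  witnesses.

  Suppose that the $k$ largest items lie in a fixed block of size $2^b$,
  with $b\ge10\log k$. After a tournament on this block, they lie on wires
  with at most $\log k\le b/10$ zeros among the first $b$ coordinates.
  There are at most $2^{H(1/10)b}\le2^{b/2}$ such wires, where $H$ is the
  binary entropy. A fixed permutation moves them into a block of size
  $2^{\lceil b/2\rceil}$. This step has depth $O(b)$. Start with $b=d$, and
  repeat until $b<10\log k$, in total depth $O(d)$. Then sort the final
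  block by Proposition~\ref{prop:upper}.
\end{proof}

\begin{theorem}\label{thm:prob}
  Let $s$ be an integer with $1\le s\le d$. The least depth of a hypercubic
  network that sorts a uniformly random permutation with probability at
  least $1-2^{-2^s}$ is $\Theta(d+s\log s)$.
\end{theorem}

\begin{proof}
  If some direction does not occur, then the largest item ends in the wrong
  half of the cube with probability $1/2$. So the depth is at least $d$.
  Now let $s$ be large, put $s'=\lfloor s/2\rfloor$ and $m=2^{s'}$, and
  suppose that the depth is at most $\frac1{100}s'\log s'$. Group the
  inputs into classes of size $m!$, by reordering the middle $m$ items.
  Proposition~\ref{prop:lower}, with $k=n/2$, shows that every class
  contains an input that is not sorted. The failure probability is
  therefore at least $1/m!>2^{-s'2^{s'}}\ge2^{-2^s}$. This proves the lower
  bound.

  For the upper bound we may assume that $d$ is large. Put
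  $b=100(s+2\lceil\log d\rceil)$, so that $b\log b=O(d+s\log s)$. If
  $b\ge d$, apply Proposition~\ref{prop:upper} directly. Otherwise start
  with the sorting network that it provides on $2^b$ wires. Apply
  Proposition~\ref{prop:extend} with $\alpha=1$ along the dimensions
  \[
    d_0=b,\qquad d_{i+1}=\min\bigl(d,\;d_i+\lfloor d_i/200\rfloor\bigr),
  \]
  until $d$ is reached. These dimensions have sum $O(d)$, so the added
  depth is $O(d)$. The successive $1$-defects satisfy $\varphi_0=0$ and
  \[
    \varphi_i\le2^{4d_i}\varphi_{i-1}+2^{-d^22^s}.
  \]
  Inductively they are all at most $2^{O(d)-d^22^s}\le2^{-2^s}$, which also
  justifies the hypothesis $\Phi_1\le1$ at each step. Conclude by
  Lemma~\ref{lem:defect}~(3).
\end{proof}

In particular, depth $O(\log n)$ is possible in Theorem~\ref{thm:select}
exactly when $\log k=O(\log n/\log\log n)$, and in Theorem~\ref{thm:prob}
exactly when $s=O(\log n/\log\log n)$.

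\begin{example}[Shuffles only]
  Suppose that unshuffles are not allowed. The word of the network then
  runs cyclically through the directions, so every piece of length at most
  $\lfloor d/4\rfloor$ has width zero. Take $k=n/2$, and start with the set
  of all items. Each application of Lemma~\ref{lem:piece} lowers $j$ by at
  most $4+2\lceil\log d\rceil$, so we can pass through
  $\Omega(d/\log d)$ such pieces while keeping $j\ge d/2$. Hence a
  shuffle-based network that finds the median has depth
  $\Omega(\log^2n/\log\log n)$. This extends to selection the bound proved
  for sorting in \cite{PS1}.
\end{example}

\end{document}
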